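# Excitation spectrum of an attractive Fermi gas. The BCS gap in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider a homogeneous gas of spin ½ fermions in any dimension. The interaction is an attractive, number conserving 2-body interaction of BCS type, which decays rapidly beyond a range $R$.

We prove that for every positive coupling constant and every sufficiently large $R$ the odd excitation spectrum has a gap, uniformly in the volume. If $R\to\infty$ after the thermodynamic limit, this gap converges to the value given by the BCS gap equation, and the gap for even excitations of non-zero spin converges to twice that value. The singlet excitations are gapless for each such $R$.

The main new tool is a local criterion for a spin gap. It applies to general $SU(2)$ invariant short-range Hamiltonians and assumes nothing about their singlet spectrum.

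## 1. Introduction

A central prediction of the theory of Bardeen, Cooper and Schrieffer [3] is that in an attractive Fermi gas an unpaired fermion costs a positive amount of energy, however large the system is. This prediction comes from replacing the Hamiltonian by a quadratic one. The error of the replacement is proportional to the volume, whereas the gap is of order one. It is therefore not clear whether the gap is a property of the original Hamiltonian.

Dereziński, Meissner and Napiórkowski [6] formulated this as a question about the joint spectrum of energy and momentum. For translation invariant attractive interactions, not necessarily local, they conjectured a positive energy gap in the thermodynamic limit. Napiórkowski's thesis [21] lists a proof of such statements, possibly in a mean-field limit, as its first open direction. For bosons, that thesis justifies the Bogoliubov spectrum in boxes that grow with the mean-field parameter (see also [7, 22]), and it names the thermodynamic limit at fixed interaction as the final goal.

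In this paper we settle the question of the gap, in the thermodynamic limit at fixed interaction, for the finite-range version of the BCS Hamiltonian with a large range. The conjectured gap exists in the odd sector and is absent in the even sector.

Section 2 contains the results and their relation to earlier work. Section 3 contains the proofs. Section 4 describes what remains open.

## 2. Formulation and discussion of the main result

### 2.1 Setup

Fix a dimension $d\ge1$, a chemical potential $\mu>0$ and a coupling constant $g>0$. Put $\tau(k)=k^2-\mu$. Fix also two real even functions $f,w\in C_c^\infty(\mathbb R^d)$ such that

- $f$ has no zeros on the Fermi sphere $k^2=\mu$;
- $w\geq0$, $\int w=1$ and $\operatorname{supp}w\subset[-1,1]^d$.

The function $f$ is a smooth version of the Debye cutoff. We set $w_R(x)=R^{-d}w(x/R)$.

The gas lives on the torus $\Lambda=\mathbb R^d/L\mathbb Z^d$. Let $a_{k\sigma}$, with $k\in\frac{2\pi}L\mathbb Z^d$ and $\sigma\in\{\uparrow,\downarrow\}$, be the annihilation operators on the fermionic Fock space. Define
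$$
c_\sigma(x)=L^{-d/2}\sum_kf(k)e^{ikx}a_{k\sigma},\qquad p(x)=c_\downarrow(x)c_\uparrow(x),\qquad B=g\,w_R*p .
$$
The Hamiltonian is
$$
H=T-\frac1g\int_\Lambda B(y)^\dagger B(y)\,dy,\qquad T=\sum_{k,\sigma}\tau(k)a^\dagger_{k\sigma}a_{k\sigma}.
$$
In the momentum representation the interaction equals
$$
V=L^{-d}\sum_{k_1+k_2=k_3+k_4}v(k_1,\dots,k_4)\,a^\dagger_{k_1\uparrow}a^\dagger_{k_2\downarrow}a_{k_3\downarrow}a_{k_4\uparrow},\qquad v=-g\,\hat w\big(R(k_1+k_2)\big)^2\prod_{i=1}^4f(k_i).\tag{2.1}
$$
The kernel $v$ is smooth and does not depend on $L$. Thus $V$ is a real, spin-independent, rapidly decaying interaction of the kind considered in [6, 21]. The Hamiltonian commutes with the momentum $P$, the particle number $N$ and the total spin $(S^1,S^2,S^3)$.

### 2.2 Mean-field limit

For $R=\infty$ only pairs of total momentum zero interact, and (2.1) becomes the reduced BCS interaction. The corresponding *dispersion relation* and *gap equation* are
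$$
\omega(k)=\sqrt{\tau(k)^2+\Delta^2f(k)^4},\qquad \frac1g=\int\frac{f(k)^4}{2\omega(k)}\frac{dk}{(2\pi)^d}.\tag{2.2}
$$
The integral decreases strictly from $\infty$ to $0$ as $\Delta$ increases from $0$ to $\infty$. Hence (2.2) has exactly one solution $\Delta>0$. The *BCS gap* is
$$
\gamma:=\min_k\omega(k)>0 .
$$

### 2.3 Excitation spectrum

Let $E=\inf\operatorname{sp}H$ and $K=H-E$. The Fock space splits into the even and the odd sector according to the parity of $N$. We write

- $\varepsilon^-$ for the lowest eigenvalue of $K$ in the odd sector;
- $\varepsilon^{\rm sp}$ for the lowest eigenvalue of $K$ among even states of non-zero total spin;
- $\epsilon^+(q)$ for the lowest eigenvalue of $K$ among even states of momentum $q\ne0$.

### 2.4 Main result

**Theorem 2.1.** *Let $\eta>0$.*

1. *There exists $R_0$ such that for all $R\ge R_0$ and all $L\ge R^2$*
$$
|\varepsilon^--\gamma|\le\eta,\qquad|\varepsilon^{\rm sp}-2\gamma|\le\eta .
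$$
2. *Let $k_1,\dots,k_n\in\mathbb R^d$. There exists $R_1$ such that for all $R\geq R_1$ and $L\ge R^2$ the joint spectrum of $(K,P)$ in the sector $S^3=-n/2$ contains a point within distance $\eta$ of $\big(\sum_j\omega(k_j),\sum_jk_j\big)$.*
3. *For every sufficiently large $R$ there exists $C_R$ such that $\epsilon^+(q)\le C_R|q|$ for all $L\ge R^2$ and all $q\in\frac{2\pi}L\mathbb Z^d$ with $0<|q|\le1$.*

There is no upper bound on $L$ and no restriction on $g$. The following consequences are immediate.

**Corollary 2.2.** *Fix $0<\eta<\gamma$ and a sufficiently large $R$.*

1. *As $L\to\infty$, the odd gap stays above $\gamma-\eta$, while the gap of $H$ on the whole Fock space is $O(1/L)$.*
2. *For $L\geq R^2$ all ground states are even singlets. If one of them has $N$ particles, then the canonical ground state energies satisfy $E_{N+1}+E_{N-1}-2E_N\ge2(\gamma-\eta)$.*

The lower bounds rest on a general theorem. It says that a low-lying state can carry spin only if, at a slightly higher energy, a volume-independent amount of spin can be found at a single site.

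**Theorem 2.3.** *Let $X$ be a finite metric space whose balls of radius $r\ge1$ contain at most $C_0r^d$ points. Let $K$ and $s_x^j$ ($x\in X$, $j=1,2,3$) be self-adjoint operators on a finite dimensional Hilbert space, with $\|s_x^j\|\le1$. Suppose that the operators $S^j=\sum_xs^j_x$ commute with $K$, and that $[S^1,s^2_x]=is^3_x$ holds together with its cyclic permutations. Suppose also that for some $M,m\ge1$*
$$
\big\|[e^{itK}s^j_xe^{-itK},s^{l}_y]\big\|\le M(1+|t|)^m(1+|x-y|)^{-3d}.\tag{2.3}
$$
*Put $Q_\delta=\mathbb 1_{]-\infty,\delta]}(K)$. There exists $c>0$, depending only on $C_0,d,m$, such that for all $\delta\in\mathbb R$ and $0<\eta\le1$*
$$
\max_{x,j}\|Q_\delta s_x^jQ_\delta\|\le c\,(\eta^m/M)^3\quad\Longrightarrow\quad S^jQ_{\delta-\eta}=0,\quad j=1,2,3 .
$$

Rigorous work on BCS theory has mostly followed two lines. One studies the BCS functional and its gap equation, taking the quasi-free approximation as given; see for example [10, 14]. The other studies the reduced Hamiltonian, $R=\infty$, for which mean-field theory becomes exact as $L\to\infty$. This goes back to Bogoliubov's school [4], Haag [9] and Thirring–Wehrl [23]. A recent result of Hainzl and Panza [11] determines its ground state energy up to a volume-independent error.

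Closer to our setting, Bru, de Siqueira Pedra and Rodrigues Alves [5] treat the pressure and the equilibrium states of lattice fermions when $R\to\infty$ after $L\to\infty$. Mastropietro [19] proves gap generation for an interaction of long but finite range in imaginary time and infinite range in space. Feldman, Magnen, Rivasseau and Trubowitz [8] analyze the Goldstone boson of short-range models in perturbation theory.

We know of no earlier proof that a short-range, number conserving attraction opens a volume-independent gap at the Fermi sphere in $d\ge2$. Part (3) of Theorem 2.1 is expected on physical grounds. It reflects the Anderson–Bogoliubov sound mode [1], and we prove it by a sum rule argument in the style of Wagner [24].

Theorem 2.3 can be compared with Knabe's local criterion [15]. The latter requires a frustration-free Hamiltonian and concerns the full gap, so it cannot apply here. Combining time averages of conserved densities with Lieb–Robinson bounds is an idea from [12, 2]. What we add is a quadratic inequality that comes from the commutation relations of $SU(2)$.

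### 2.5 Outline of the proof

The lower bound has three steps.

First we show that the local order parameter has modulus close to $\Delta$ in every low-lying state. An estimate of the energy per volume cannot give this, since it does not detect a single vortex. We use Lieb's spin reflection positivity [17] to remove the phase of the order parameter, and then we repair its modulus locally.

Next we show that the matrix elements of the spin density between low-lying states are $O(R^{-n})$ for every $n$. This uses the linearity of the equation of motion in the fermion field.

Finally, Theorem 2.3 turns this smallness into the exact vanishing of the total spin.

## 3. Proofs of the theorems

### 3.1 Miscellanea

Except in Subsection 3.2, $R$ is large, $L\ge R^2$, and the constants $C,c>0$ do not depend on $R$ and $L$. We write $\mathcal LA=[H,A]$.

**Lattice representation.** Fix $\Gamma$ such that $\operatorname{supp}f\subset\{|k|<\Gamma\}$ and $\Gamma^2-\mu>2\gamma$. For part (2) we also require $\Gamma>1+\max|k_j|$. Choose $h$ with $3\Gamma\le\pi/h\le4\Gamma$ such that $L/h$ is an odd integer.

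We delete the modes outside $]-\pi/h,\pi/h[^d$. For $|k|>\Gamma$ we modify $\tau$ so that it remains smooth, even and larger than $2\gamma$, and is constant for $|k|\ge2\Gamma$. We modify $\omega$ accordingly.

The modes with $|k|>\Gamma$ do not interact. In both models they are empty in every eigenvector with $K\le2\gamma$, and the two models coincide on the subspace where they are empty. We may therefore work with the modified model up to the end of Subsection 3.7.

Let $X=h\mathbb Z^d/L\mathbb Z^d$ and $a_{x\sigma}=|X|^{-1/2}\sum_ke^{ikx}a_{k\sigma}$ for $x\in X$. Then
$$
c_\sigma(y)=\sum_{x\in X}\phi(y-x)a_{x\sigma},\qquad \phi(y)=h^{d/2}L^{-d}\sum_kf(k)e^{iky}.
$$
We regard functions of $k$ as Fourier multipliers on $\ell^2(X)$. By Poisson summation, $\phi$ and the kernels of $\tau$, $f^2$ and $\omega^{\pm1}$ are real and decay faster than any power, uniformly in $L$. The kernel of $f^2$ is $\int_\Lambda\phi(y-x)\phi(y-x')\,dy$.

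It follows that $H=\sum_ZH_Z$, where $H_Z$ is even and supported on a set $Z\subset X$ of at most four sites, and
$$
\sup_x\sum_{Z\ni x}\|H_Z\|\,(1+\operatorname{diam}Z/R)^n\le C_n\quad\text{for all }n.\tag{3.1}
$$

**Norms.** For a polynomial $A$ in the $a_{x\sigma},a^\dagger_{x\sigma}$, let $|A|_{\rm tot}$ be the sum of the moduli of its coefficients. Let $|A|_{\rm loc}$ be the maximum over $x$ of the same sum restricted to monomials involving the site $x$. An even monomial commutes with all monomials on other sites. Hence, for polynomials of bounded degree one of which is even,
$$
\|[A,A']\|\le|[A,A']|_{\rm tot}\le C|A|_{\rm loc}|A'|_{\rm tot}.\tag{3.2}
$$
We have $|H|_{\rm loc}\le C$, $|B(y)|_{\rm tot}\le C$ and $|B(y)|_{\rm loc}\le CR^{-d}$. The last two bounds also hold for $R\nabla B(y)$.

Put $\|\Phi\|_n=\|(K+1)^n\Phi\|$. Since $(K+1)^nA=\sum_j\binom nj(\mathcal L^jA)(K+1)^{n-j}$, every $A$ of bounded degree with $|A|_{\rm tot}\le C$ satisfies
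$$
\|A\Phi\|_n\le C_n\|\Phi\|_n,\qquad n=0,1,2,\dots\tag{3.3}
$$

**Propagation.** Let $s^j_x=\frac12a_x^\dagger\sigma^ja_x$ be the spin at $x\in X$.

**Lemma 3.1.** *The bound (2.3) holds with $m=6d$ and $M=CR^{6d}$.*

*Proof.* We may assume $|x-y|\ge1$. Put $\rho=R|x-y|^{1/2}$ and let $H'$ be the sum of the $H_Z$ with $\operatorname{diam}Z\le\rho$. We use the Lieb–Robinson bound for even interactions of range $\rho$ [18, 13, 20]. For every even $O$ supported in $Y\subset X$ it gives
$$
\big\|[e^{itH'}s_x^je^{-itH'},O]\big\|\le2\|O\|\min\big(1,e^{C|t|-\operatorname{dist}(x,Y)/\rho}\big).
$$
Here $C$ depends only on the bounds for $|Z|$ and $\sup_z\sum_{Z\ni z}\|H_Z\|$. For $O=s^l_y$ the right hand side is at most $C\big((1+|t|)\rho/|x-y|\big)^{6d}$, which has the required form.

Now apply the same bound to the omitted $H_Z$, and use Duhamel's formula and (3.1) with $n=7d$. The evolutions of $s_x^j$ under $H$ and $H'$ differ in norm by at most
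$$
C|t|\,\big(\rho(1+|t|)\big)^d(R/\rho)^{7d}\le CR^d(1+|t|)^{d+1}|x-y|^{-3d}.\qquad\square
$$

### 3.2 Proof of Theorem 2.3

Write $A(t)=e^{itK}Ae^{-itK}$. Choose a Schwartz function $\vartheta\ge0$ with $\int\vartheta=1$ and $\operatorname{supp}\hat\vartheta\subset[-1,1]$. For $n\geq0$ set
$$
\eta_n=2^{-n-1}\eta,\qquad\delta_n=\delta-\eta_0-\dots-\eta_n,\qquad G_nA=\int\vartheta(t)A(t/\eta_n)\,dt,\qquad \mathcal A_n=G_n\cdots G_0 .
$$
The operator $\mathcal A_nA$ changes the energy by at most $\eta_n$. It is an average of $A(t)$ over a probability measure whose $m$-th moment is at most $C\eta_n^{-m}$, by Minkowski's inequality. Define
$$
z_n=\max_{x,j}\|(\mathcal A_ns^j_x)Q_{\delta_n}\|\le1 .
$$
Then $z_0\le\max\|Q_\delta s_x^jQ_\delta\|$.

Since $S^1$ is conserved, $S^1=\sum_y\mathcal A_ns^1_y$, and $\mathcal A_n$ commutes with $[S^1,\cdot\,]$. Hence
$$
i\,\mathcal A_ns^3_x=\sum_y[\mathcal A_ns^1_y,\mathcal A_ns^2_x],\tag{3.4}
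$$
and similarly for the cyclic permutations.

Let $n\ge1$. The operator $\mathcal A_ns$ maps $\operatorname{Ran}Q_{\delta_n}$ into $\operatorname{Ran}Q_{\delta_{n-1}}$. Moreover $\|(\mathcal A_ns)Q_{\delta_{n-1}}\|\le z_{n-1}$, because $G_n$ is an average over the dynamics. So each commutator in (3.4) has norm at most $2z_{n-1}^2$ on $\operatorname{Ran}Q_{\delta_n}$. We use this for $|x-y|\le r$, and we use (2.3) for $|x-y|>r$. For all $r\ge1$ we obtain
$$
z_n\le Cr^dz_{n-1}^2+CM\eta_n^{-m}r^{-2d}.
$$
Choose $r^d=z_{n-1}^{-2/3}$, or let $r\to\infty$ if $z_{n-1}=0$. Then
$$
z_n\le C_12^{mn}z_{n-1}^{4/3},\qquad C_1=CM\eta^{-m}.
$$
If $z_0\le(2^{4m}C_1)^{-3}$, induction gives $z_n\le2^{-3mn}z_0$. Therefore $\|S^jQ_{\delta-\eta}\|\le|X|z_n\to0$. $\square$

### 3.3 Bounds on the energy

Let $\mathcal C_r=[-r,r]^d$ and $\ell=\lceil R\log^2R\rceil$. Errors of size $C\ell^dR^{-1/2}$ will be bounded by $R^{d-1/4}$. For a bounded complex function $D$ on $\Lambda$ put
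$$
F(D)=\inf\operatorname{sp}\Big(T-\frac1g\int_{\Lambda\setminus\mathcal C_\ell}B^\dagger B-\int_\Lambda(\bar Dp+Dp^\dagger)\Big).
$$

**Lemma 3.2.** *If $|D|\le D'$, then $F(D)\ge F(D')$. Moreover, $H$ has a ground state of momentum zero.*

*Proof.* As in [17], write the Fock space as the tensor square of the spinless one, with $a_{x\uparrow}=a_x\otimes1$ and $a_{x\downarrow}=(-1)^N\otimes a_x$. Conjugation by $(-1)^{N(N-1)/2}\otimes1$ turns $p(x)$ into $c(x)\otimes c(x)$ and leaves $T$ and $P$ unchanged.

Each of $p(x)$, $p(x)^\dagger$, $e^{-tT}$ and $e^{iyP}$ is now of the form $A\otimes A$, with $A$ real in the occupation number basis over $X$. For $e^{iyP}$ this uses the symmetry of the set of momenta. So any product of these operators has a non-negative trace.

Expand the partition function of the Hamiltonian defining $F(D)$ in a Dyson series around $T$. Each term is bounded in modulus by the corresponding term for $D'$. Letting the inverse temperature $\beta$ tend to infinity proves the first claim.

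The same expansion gives $\operatorname{Tr}(e^{iyP}e^{-\beta H})\ge0$. Hence $\operatorname{Tr}(e^{iyP}\Pi)\ge0$, where $\Pi$ is the ground state projection. This continuous function of $y$ is positive at $y=0$. Its average over $\Lambda$, which is the number of ground states with $P=0$, is therefore positive. $\square$

For $s\geq0$ define
$$
e_0(s)=\int\Big(\tau-\sqrt{\tau^2+s^2f^4}\Big)\frac{dk}{(2\pi)^d},\qquad U(s)=e_0(s)-e_0(\Delta)+\frac{s^2-\Delta^2}g .
$$
The function $e_0$ is decreasing and Lipschitz. As a function of $s^2>0$, $U$ has a positive second derivative, and by (2.2) it is stationary at $\Delta^2$. Hence
$$
c(s-\Delta)^2\le U(s)\le C(s-\Delta)^2.\tag{3.5}
$$

The next lemma is a local form of the Lebowitz–Penrose argument [16].

**Lemma 3.3.** *Let $D_1,D_2$ be bounded by $C$, have Lipschitz constants at most $C/R$, and coincide outside $\mathcal C_{\ell-3R}$. Then*
$$
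\Big|F(D_1)-F(D_2)-\int\big(e_0(|D_1|)-e_0(|D_2|)\big)\Big|\le R^{d-1/4}.
$$

*Proof.* Cover $\mathcal C_{\ell-3R}$ by disjoint cubes of side $b=h\lceil\sqrt R\rceil$, made of lattice cells and contained in $\mathcal C_{\ell-2R}$. These cubes and the complement of their union form a partition of $\Lambda$.

Delete the hopping terms of $T$ between different parts. In each $c_\sigma(y)$ keep only the sites in the part containing $y$. By the decay of the kernels, the Hamiltonian changes in norm by at most a constant times the total area of the faces, that is, by $C\ell^d/b$.

The result is a sum of even operators on disjoint sets of sites, so its ground state energy is the sum of theirs. The outer operator contains the whole quartic term, and it is the same for $D_1$ and $D_2$.

In each cube we replace $D_i$ by its value $D$ at the center, at a cost $Cb^{d+1}/R$. We then pass to periodic boundary conditions, at a cost $Cb^{d-1}$. The resulting quadratic Hamiltonian has ground state energy
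$$
\sum_{k\in\frac{2\pi}b\mathbb Z^d}\Big(\tau(k)-\sqrt{\tau(k)^2+|D|^2f(k)^4}\Big)=b^de_0(|D|)+O(b^{d-1}),
$$
since the summand is Lipschitz and compactly supported. All errors add up to $O(\ell^dR^{-1/2})$. $\square$

For a function $\varphi$ supported in $\mathcal C_\ell$ put
$$
\Theta_\varphi=\frac1g\int_{\mathcal C_\ell}(B-\varphi)^\dagger(B-\varphi),\qquad
\mathcal E(\varphi)=\inf\operatorname{sp}(H+\Theta_\varphi)=F(w_R*\varphi)+\frac1g\int|\varphi|^2 .
$$
Clearly $\mathcal E(\varphi)\ge E$.

**Lemma 3.4.** *Let $|\varphi|\le C$, $D=w_R*\varphi$ and $u=\big||D(0)|-\Delta\big|$. Then*
$$
\mathcal E(\varphi)\ge E+cR^du^{d+2}-R^{d-1/4}.
$$

*Proof.* Introduce the excess energy density
$$
\mathfrak e_\varphi(x)=U(|D(x)|)+\frac1g\int w_R(x-y)|\varphi(y)-D(x)|^2dy .
$$
Up to an additive constant it equals $e_0(|D|)+g^{-1}w_R*|\varphi|^2$. By (3.5) and the triangle inequality,
$$
\mathfrak e_\varphi\ge c\,w_R*(|\varphi|-\Delta)^2,\qquad\text{and}\qquad\mathfrak e_\varphi\le C\,w_R*(\varphi-\Delta)^2\ \text{ if }\varphi\ge0.\tag{3.6}
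$$

Let $2R\le r\le\ell-5R$. Put $\varphi'=\Delta$ on $\mathcal C_r$ and $\varphi'=|\varphi|$ elsewhere, and set $D'=w_R*\varphi'$. By (3.6), $\mathfrak e_{\varphi'}\le C\mathfrak e_\varphi$ everywhere, and $\mathfrak e_{\varphi'}=0$ on $\mathcal C_{r-R}$. Outside $\mathcal C_{r+R}$ we have $D'\ge|D|$.

Choose $0\le\chi\le1$ with Lipschitz constant $C/R$, equal to $1$ on $\mathcal C_{r+R}$ and to $0$ outside $\mathcal C_{r+2R}$. Put $D''=\chi|D|+(1-\chi)D'$. Then $D''\ge|D|$ everywhere and $D''\le D'$ outside $\mathcal C_{r+R}$. Lemmas 3.2 and 3.3 and the monotonicity of $e_0$ give
$$
F(D)-F(D')\ge F(D'')-F(D')\ge\int_{\mathcal C_{r+R}}\big(e_0(|D|)-e_0(D')\big)-R^{d-1/4}.
$$
The function $|\varphi|^2-\varphi'^2$ is supported in $\mathcal C_r$, so its integral equals $\int_{\mathcal C_{r+R}}w_R*(|\varphi|^2-\varphi'^2)$.

Set $I(r)=\int_{\mathcal C_r}\mathfrak e_\varphi$ and $Y=\mathcal E(\varphi)-E+R^{d-1/4}$. Since $\mathcal E(\varphi')\ge E$, we obtain
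$$
Y\ge\int_{\mathcal C_{r+R}}(\mathfrak e_\varphi-\mathfrak e_{\varphi'})\ge I(r-R)-C\big(I(r+R)-I(r-R)\big).
$$
Following Widman's hole-filling argument [25], we rewrite this as
$$
I(r-R)\le\theta I(r+R)+(1-\theta)Y,\qquad \theta=\frac C{1+C}<1 .
$$
We iterate over $r=2R,4R,\dots$, at least $\frac13\log^2R$ times. Since $I(\ell)\le C\ell^d$, this gives $I(R)\le Y+1\le2Y$.

Finally, $u\le C$ and $D$ has Lipschitz constant $C/R$. Hence $\big||D|-\Delta\big|\ge u/2$ on $\mathcal C_{cuR}\subset\mathcal C_R$, and (3.5) gives $I(R)\ge cR^du^{d+2}$. $\square$

### 3.4 Order parameter

We first show that it costs little energy to pin the fields $B(y)$ in $\mathcal C_\ell$. This is a local version of the approximating Hamiltonian method [4].

**Lemma 3.5.** *Let $A$ be a self-adjoint even polynomial of degree at most $4$ with $|A|_{\rm loc}\le C$. There exists $\varphi$, supported in $\mathcal C_\ell$ and with $|\varphi|\le C$, such that*
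$$
\inf\operatorname{sp}(A+2\Theta_\varphi)\le\inf\operatorname{sp}A+R^{d-1/4}.
$$

*Proof.* Divide $\mathcal C_\ell$ into unit cubes and take $\varphi=z+iz'$ constant on each of them. On each cube replace $B(y)$ by its value $M+iM'$ at the center, where $M,M'$ are self-adjoint. We have $\|\nabla B\|\le C/R$ and $\|[M,M']\|\le CR^{-d}$. So, up to an error $C\ell^d/R$, the operator $2\Theta_\varphi$ is a sum of $O(\ell^d)$ terms of the form $\frac2g(M-z)^2$.

We add these terms one at a time, each time choosing $z$ with $|z|\le\|M\|$. Let $A'$ be the operator obtained so far. The sum of $w_R(y-x)$ over the centers $y$ is bounded, so $|A'|_{\rm loc}\le C$ at every stage. Then (3.2) gives $\|[M,[M,A']]\|\le CR^{-d}$.

Put $\chi_z=(\pi\sigma^2)^{-1/4}e^{-(M-z)^2/2\sigma^2}$. In an eigenbasis of $M$ one checks that
$$
\int\chi_z^2\,dz=1,\qquad\int\chi_z(M-z)^2\chi_z\,dz=\frac{\sigma^2}2,\qquad\int\chi_zA'\chi_z\,dz=\mathbb E\,e^{i\xi M}A'e^{-i\xi M},
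$$
where $\xi$ is a centered Gaussian variable of variance $1/(2\sigma^2)$. By Taylor's formula, the last operator differs from $A'$ by at most $C\sigma^{-2}R^{-d}$.

Take $\sigma^2=R^{-d/2}$ and use the trial vectors $\chi_z\Phi$, where $\Phi$ is a ground state of $A'$. For some $z$ we get
$$
\inf\operatorname{sp}\big(A'+\tfrac2g(M-z)^2\big)\le\inf\operatorname{sp}A'+CR^{-d/2}.
$$
Moving $z$ to the nearest point of $[-\|M\|,\|M\|]$ can only decrease the left hand side. The total error is $O(\ell^dR^{-1/2})$. $\square$

Define the *order parameter* and a small number
$$
\hat\Delta=w_R*B,\qquad \alpha=R^{-1/(16d+16)}.
$$
Let $\mathcal S$ be the set consisting of the scalar $\alpha$ and the operators
$$
\hat\Delta(x)^\dagger\hat\Delta(x)-\Delta^2,\qquad\mathcal L\hat\Delta(x),\qquad\mathcal L\big(\hat\Delta(x)^\dagger\big),\qquad x\in\Lambda .
$$

**Proposition 3.6.** *For $W\in\mathcal S$ and $n=0,1,\dots$ we have $\|W\Phi\|_n\le C_n\alpha\|\Phi\|_{2n+1}$.*

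*Proof.* It suffices to prove
$$
\pm W\le C\alpha^2(K+1)\tag{3.7}
$$
for $W=\hat\Delta(0)^\dagger\hat\Delta(0)-\Delta^2$ and for $W=i\mathcal LM$, where $M$ is the real or the imaginary part of $\hat\Delta(0)$. Indeed, (3.7) and (3.3) imply
$$
\|W\Phi\|_n^2\le\|W\Phi\|_{-1}\|W\Phi\|_{2n+1}\le C_n\alpha^2\|\Phi\|^2_{2n+1},
$$
and the other points $x$ follow by translation invariance.

Let $W=i\mathcal LM$. Taylor's formula and (3.2) give
$$
0\le e^{-isM}Ke^{isM}\le K+sW+Cs^2R^{-d}.
$$
Taking $s=\mp R^{d/2}$ proves (3.7).

Now let $W=\hat\Delta(0)^\dagger\hat\Delta(0)-\Delta^2$ and $\lambda=R^{-1/8}$. Apply Lemma 3.5 to $A=H\mp\lambda R^dW$, and let $D,u$ be as in Lemma 3.4. By the Schwarz inequality, $Z=\hat\Delta(0)-D(0)$ satisfies $Z^\dagger Z\le CR^{-d}\Theta_\varphi$. For all $t>0$,
$$
\pm W\le Cu+Ct+(1+t^{-1})Z^\dagger Z .
$$
Choosing for $t$ a large multiple of $\lambda$, we get $\pm\lambda R^dW\le CR^d(\lambda u+\lambda^2)+\Theta_\varphi$. Since $R^{-1/4}=\lambda^2$, Lemmas 3.5 and 3.4 yield
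$$
\inf\operatorname{sp}A\ge\mathcal E(\varphi)-CR^d(\lambda u+\lambda^2)\ge E+R^d\big(cu^{d+2}-C\lambda u-C\lambda^2\big)\ge E-CR^d\lambda^{1+\frac1{d+1}}.
$$
Dividing by $\lambda R^d$ gives (3.7), because $\lambda^{1/(d+1)}=\alpha^2$. $\square$

### 3.5 Quasiparticle operators

Introduce the Nambu fields $\psi_{x,1}=a_{x\uparrow}$ and $\psi_{x,2}=a^\dagger_{x\downarrow}$, and write $i=(x,\nu)$. They obey the anticommutation relations of annihilation operators. In particular, all $\psi_i$ anticommute with each other. Each of them lowers $S^3$ by $\frac12$.

By a *superposition* we mean a sum or integral with scalar coefficients whose moduli add up to at most a constant. A *mean field* is an operator $\sum m_{ij}\psi_i^\dagger\psi_j$ with
$$
\sum_{i,j}|m_{ij}|\le C,\qquad\sup_i\sum_j(|m_{ij}|+|m_{ji}|)\le CR^{-d}.
$$
Let $\mathcal V$ denote the superpositions of the $\psi_i$. Let $\mathcal M$ denote the superpositions of products of boundedly many mean fields, the empty product included. Symbols such as $\mathcal{MV}$ and $\mathcal{SMV}$ denote superpositions of the corresponding products. All implicit bounds are uniform in $R$, $L$ and the positions involved.

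The commutator of two mean fields with matrices $m,m'$ has the matrix $[m,m']$. The commutator of a mean field with $\psi_i$ is $-\sum_jm_{ij}\psi_j$. Hence
$$
[\mathcal M,\mathcal M]\subset R^{-d}\mathcal M,\qquad[\mathcal M,\mathcal V]\subset R^{-d}\mathcal{MV}.\tag{3.8}
$$
The operators $B(x)$, $\hat\Delta(x)$, $R\nabla\hat\Delta(x)$ and their adjoints are mean fields. In particular,
$$
\hat\Delta(x)-\hat\Delta(y)\in R^{-1}|x-y|\,\mathcal M.\tag{3.9}
$$

We also have $\mathcal S\subset\mathcal M$. To see this, write
$$
\mathcal L\hat\Delta(x)=[T,\hat\Delta(x)]-\frac1g\int[B(y)^\dagger,\hat\Delta(x)]\,B(y)\,dy .
$$
The first term is a mean field. The commutator under the integral lies in $R^{-d}(1+|x-y|/R)^{-d-1}\mathcal M$. This follows from (3.8) when $|x-y|\le CR$, and from the rapid decay of $\phi$ otherwise.

**Lemma 3.7.** *There is a decomposition $\psi_i=b_i^++b_i^-$ with $b_i^\pm\in\mathcal{MV}$ and*
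$$
\mathcal Lb^\pm=\pm\omega b^\pm+r^\pm,\qquad r_i^\pm\in\mathcal{SMV}.
$$
*Here $\omega$ acts on the site index.*

*Proof.* The exact equations of motion are
$$
\begin{aligned}
\mathcal L\psi_{x,1}&=-(\tau\psi_1)_x+\int\phi(y-x)\,c_\downarrow(y)^\dagger\hat\Delta(y)\,dy,\\
\mathcal L\psi_{x,2}&=(\tau\psi_2)_x+\int\phi(y-x)\,\hat\Delta(y)^\dagger c_\uparrow(y)\,dy .
\end{aligned}
$$
By (3.8) and (3.9), $\mathcal L\psi=\chi$ modulo $R^{-1}\mathcal{MV}$, where
$$
\chi_{x,1}=-(\tau\psi_1)_x+\hat\Delta(x)(f^2\psi_2)_x,\qquad\chi_{x,2}=(\tau\psi_2)_x+\hat\Delta(x)^\dagger(f^2\psi_1)_x.\tag{3.10}
$$
Apply $\mathcal L$ once more. Modulo $R^{-1}\mathcal{MV}$ we can move $\hat\Delta$ through the multipliers $\tau$ and $f^2$. The terms containing $\tau f^2$ cancel, and
$$
\begin{aligned}
\mathcal L\chi_1&=\tau^2\psi_1+\hat\Delta^\dagger\hat\Delta f^4\psi_1+(\mathcal L\hat\Delta)f^2\psi_2,\\
\mathcal L\chi_2&=\tau^2\psi_2+\hat\Delta^\dagger\hat\Delta f^4\psi_2+\mathcal L(\hat\Delta^\dagger)f^2\psi_1 .
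\end{aligned}
$$
Since $R^{-1}\le\alpha$, we have $\mathcal L\psi=\chi$ and $\mathcal L\chi=\omega^2\psi$ modulo $\mathcal{SMV}$. Set $b^\pm=\frac12(\psi\pm\omega^{-1}\chi)$. $\square$

### 3.6 Lower bound

**Proposition 3.8.** *Fix $0\le\kappa<\gamma$ and $0\le\delta<\gamma+\kappa$. Let $Q$ be the projection onto the states with $K\le\delta$ in one parity sector. Assume that $K\ge\kappa$ in the other sector. Then for every $n$*
$$
\|Qs_x^jQ\|\le C_n\alpha^n .
$$

*Proof.* We have $s^1_x-is^2_x=\psi_{x,2}\psi_{x,1}$, and $Q$ commutes with spin rotations. So it suffices to estimate $Q\psi_{x,2}\psi_{x,1}Q$.

A *word* is an operator
$$
e^{\kappa\theta}\,QA_0e^{-t_1K}A_1\cdots e^{-t_mK}A_mQ,\qquad t_1,\dots,t_m\ge0,
$$
in which two of the letters $A_l$ belong to $\mathcal V$ and the others belong to $\mathcal M$. Here $\theta$ is the sum of the times standing between the two letters from $\mathcal V$. A word has *order* $n$ if at least $n$ of its letters belong to $\mathcal S$. The constants below depend on $m$ and on the bounds for the letters, but not on the times.

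The propagators between the two letters from $\mathcal V$ act in the sector where $K\ge\kappa$. So all propagators, with $e^{\kappa\theta}$ distributed among them, are contractions in each norm $\|\cdot\|_l$. All these norms are bounded on the unit ball of $\operatorname{Ran}Q$. By (3.3) and Proposition 3.6, a word of order $n$ therefore has norm at most $C\alpha^n$.

Our operator is a word of order $0$. Thus the proposition follows by applying the following claim $n$ times.

*Claim. A word of order $n$ is a superposition of words of order $n+1$ and of bounded length, multiplied on the left and on the right by contractions.*

Pick one of the two letters from $\mathcal V$. We may assume that it is $\psi_i=b_i^++b_i^-$. We move $b_i^-$ to the right end of the word and $b_i^+$ to the left end. Lemma 3.7 gives the pull-through formulas
$$
\begin{aligned}
b^-e^{-tK}&=e^{-tK}(e^{-t\omega}b^-)+\int_0^te^{-sK}(e^{-s\omega}r^-)e^{-(t-s)K}ds,\\
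e^{-tK}b^+&=(e^{-t\omega}b^+)e^{-tK}-\int_0^te^{-(t-s)K}(e^{-s\omega}r^+)e^{-sK}ds .
\end{aligned}\tag{3.11}
$$
Since $\omega$ is smooth, periodic and at least $\gamma$, the kernel of $e^{-s\omega}$ has $\ell^1$ norm at most $C(1+s)^{d+1}e^{-\gamma s}$. When the moving letter has passed a total time $s$, the quantity $\theta$ has changed by at most $s$. So a term produced at that point carries a weight of at most
$$
C(1+s)^{d+1}e^{-(\gamma-\kappa)s},
$$
which is bounded and integrable in $s$. There are four kinds of terms.

(a) The integrals in (3.11) contain $r^\pm\in\mathcal{SMV}$, so they have order $n+1$.

(b) Passing a letter $A\in\mathcal M$ produces $[b^\pm,A]\in R^{-d}\mathcal{MV}$. This may remove one letter from $\mathcal S$, but the factor $R^{-d}\le\alpha^2$ supplies two.

(c) Passing the other letter $A\in\mathcal V$ produces $\{b^\pm,A\}$. Since $\{\psi_j,A\}=0$, for $M\in\mathcal M$ we have
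$$
\{M\psi_j,A\}=[A,M]\psi_j\in R^{-d}\mathcal{MVV}.
$$
So the two letters from $\mathcal V$ survive, and the order increases.

(d) Finally, $b^-$ reaches the right end. Multiply the first formula of (3.11) on the right by $Qe^{tK}$ and let $t\to\infty$. Since $\delta<\gamma+\kappa$, we obtain
$$
b^-Q=\int_0^\infty e^{(\delta-\kappa)s}\;e^{-s(K-\kappa)}(e^{-s\omega}r^-)Q\;\big(Qe^{s(K-\delta)}\big)\,ds .
$$
The new propagator stands between the two letters from $\mathcal V$, and the last factor is a contraction. The additional weight $C(1+s)^{d+1}e^{-(\gamma+\kappa-\delta)s}$ is integrable. So we again get words of order $n+1$. The term $Qb^+$ is treated in the same way with the second formula of (3.11).

This proves the claim. $\square$

*Proof of the lower bounds in Theorem 2.1 (1).* Let $\eta>0$ be small. The operators $K$ and $s^j_x$ preserve parity, so Theorem 2.3 can be applied in each sector separately. By Lemma 3.1, its hypothesis reads
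$$
\max_{x,j}\|Q_\delta s_x^jQ_\delta\|\le c\,(\eta/R)^{18d}.
$$
Whenever Proposition 3.8 applies, it yields this bound for large $R$, if we fix $n>18d(16d+16)$.

Consider first the odd sector, with $\kappa=0$ and $\delta=\gamma-\eta$. All odd states with $K\le\gamma-2\eta$ then have spin zero. But odd states have half-integer spin, so there are no such states. Hence $\varepsilon^->\gamma-2\eta$.

Now consider the even sector. By what we have just shown, we can take $\kappa=\gamma-2\eta$ and $\delta=2\gamma-3\eta$. We conclude that $\varepsilon^{\rm sp}>2\gamma-4\eta$. As $\eta$ was arbitrary, this proves both lower bounds. $\square$

In particular, all ground states are even singlets. Using Lemma 3.2, we fix a normalized ground state $\Psi_0$ with momentum zero and a definite particle number.

### 3.7 Upper bound

*Proof of Theorem 2.1 (2).* By continuity of $\omega$ we may assume that the $k_j$ are distinct. Let $\eta'>0$ be small. Choose non-zero smooth functions $u_j$ supported in disjoint balls of radius $\eta'$ around the points $-k_j$. Put
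$$
\psi_1^{(j)}=\mathcal N_j\sum_ku_j(k)a_{k\uparrow},\qquad\psi_2^{(j)}=\mathcal N_j\sum_ku_j(k)a^\dagger_{-k\downarrow},\qquad\mathcal N_j^{-2}=\sum_k|u_j(k)|^2 .
$$
These operators have norm one. They belong to $\mathcal V$, and their coefficients decay rapidly away from $x=0$, with constants depending on $\eta'$.

Let $(U_j,V_j)$ be a real unit eigenvector, with eigenvalue $\omega(k_j)$, of the matrix
$$
\begin{pmatrix}-\tau(k_j)&\Delta f(k_j)^2\\ \Delta f(k_j)^2&\tau(k_j)\end{pmatrix}.
$$
Define
$$
\beta_j=U_j\psi_1^{(j)}+V_j\Delta^{-1}\hat\Delta(0)\psi_2^{(j)} .
$$

Write $A\approx A'$ if $A-A'$ is a sum of two terms. The first has norm at most $C\eta'$, with $C$ independent of $\eta'$. The second is a superposition of products of elements of $\mathcal M$, $\mathcal V$ and $\mathcal V^\dagger$, each containing a factor from $\mathcal S$.

On $\operatorname{supp}u_j$ the functions $\tau$, $f^2$ and $-k$ differ from $\tau(k_j)$, $f(k_j)^2$ and $k_j$ by $O(\eta')$. Also $\|[P,\hat\Delta(0)]\|\le C/R$. Hence (3.8)–(3.10) give
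$$
\mathcal L\beta_j\approx\omega(k_j)\beta_j,\qquad\mathcal L(\beta_j^\dagger)\approx-\omega(k_j)\beta_j^\dagger,\qquad[P,\beta_j]\approx k_j\beta_j,\qquad\{\beta_i^\dagger,\beta_j\}\approx\delta_{ij}.
$$
Suppose that one of these errors is inserted in a product of at most $2n$ operators $\beta_j,\beta_j^\dagger$ acting on $\Psi_0$. By (3.3) and Proposition 3.6, the resulting vector has norm at most $\varrho:=C\eta'+C_{\eta'}\alpha$.

The second relation gives $\|(K+\omega(k_j))\beta_j^\dagger\Psi_0\|\le\varrho$, so $\|\beta_j^\dagger\Psi_0\|\le\varrho/\gamma$. Let $\Phi=\beta_1\cdots\beta_n\Psi_0$. The last relation now gives $\|\Phi\|^2=1+O(\varrho)$. The first and the third give
$$
\Big\|\Big(K-\sum_j\omega(k_j)\Big)\Phi\Big\|+\Big\|\Big(P-\sum_jk_j\Big)\Phi\Big\|=O(\varrho).
$$
The vector $\Phi$ has $S^3=-n/2$. It contains no particles with $|k|>\Gamma$, so these estimates hold in the original model as well. Choose first $\eta'$ small and then $R$ large. The spectral theorem completes the proof. $\square$

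Take $n=1$ and $n=2$, with each $k_j$ a minimizer of $\omega$. This gives the upper bounds in Theorem 2.1 (1).

### 3.8 Even sector

*Proof of Theorem 2.1 (3).* We return to the original model. The state $\Psi_0$ occupies only modes with $|k|\le\Gamma$, so its particle number satisfies $N\le CL^d$. Since $V\le0$, we have $E\le\inf\operatorname{sp}T\le-cL^d$. As operators, $H\ge T-g\int p^\dagger p\ge-CN$. Hence the particle number of $\Psi_0$ also satisfies $N\ge cL^d$.

Let $t=|q|$, $m_0(k)=1$ and $m_1(k)=k\cdot q/t$. The operators
$$
A_j=\sum_{k,\sigma}m_j(k+q/2)\,a^\dagger_{k+q,\sigma}a_{k\sigma},\qquad j=0,1,
$$
satisfy $[A_0^\dagger,A_1]=tN$. We claim that
$$
d_j:=\big\langle\Psi_0\big|[A_j^\dagger,[H,A_j]]\Psi_0\big\rangle\le C_Rt^2L^d.\tag{3.12}
$$

The kinetic energy contributes $2t^2N$ for $j=0$. For $j=1$ it contributes the expectation of $t^2\sum(6m_1(k)^2+t^2/2)a_{k\sigma}^\dagger a_{k\sigma}$. Both are $O(t^2L^d)$.

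The commutator $[V,A_j]$ has the form (2.1), with the constraint $k_1+k_2=k_3+k_4+q$ and the kernel
$$
\sum_{i=3,4}m_j(k_i+\tfrac q2)\,v(\dots,k_i+q,\dots)-\sum_{i=1,2}m_j(k_i-\tfrac q2)\,v(\dots,k_i-q,\dots).
$$
This kernel equals $\big(m_j(k_3)+m_j(k_4)-m_j(k_1)-m_j(k_2)\big)v+O(t)$. Under the constraint, the bracket is $0$ or $-t$. So the kernel can be taken to be $O(t)$ in every $C^n$ norm, with bounded support.

Repeating the argument, we see that $[A_j^\dagger,[V,A_j]]$ has the form (2.1) with a kernel that is $O(t^2)$ in every $C^n$ norm. After a Fourier transformation, this operator is an integral over $\Lambda$ of products of four bounded smeared fields, with a rapidly decaying weight of size $O(t^2)$ in their relative positions. Its norm is therefore at most $C_Rt^2L^d$. This proves (3.12).

The vectors $A_j\Psi_0$ and $A_j^\dagger\Psi_0$ are even and have momenta $\pm q$. By reflection symmetry, $\epsilon^+(-q)=\epsilon^+(q)$. Hence
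$$
d_j\ge\epsilon^+(q)\big(\|A_j\Psi_0\|^2+\|A_j^\dagger\Psi_0\|^2\big).
$$
The Schwarz inequality applied to $tN=\langle\Psi_0|[A_0^\dagger,A_1]\Psi_0\rangle$ now gives
$$
\epsilon^+(q)\,tN\le\sqrt{d_0d_1}\le C_Rt^2L^d .
$$
Since $N\ge cL^d$, the proof is complete. $\square$

## 4. Summary and outlook

### 4.1 Summary

For the BCS interaction with a large but fixed range, the excitation spectrum has the following structure in arbitrarily large volume. Up to an error that vanishes as $R\to\infty$, odd states begin at the energy $\gamma$, and even states with non-zero spin begin at $2\gamma$. Every point of the quasiparticle spectrum predicted by BCS theory is close to a point of the true energy-momentum spectrum. In addition there are gapless singlet excitations, which the Hartree–Fock–Bogoliubov approximation misses.

### 4.2 Outlook

We have not proven a lower bound for the singlet branch. Hence the positivity of the critical velocity, also conjectured in [6], remains open.

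Our proof also does not cover local pair potentials at weak coupling. Theorem 2.3, however, does not use the mean-field structure. For any $SU(2)$ invariant short-range lattice model it reduces the existence of an odd gap to a local estimate of finite precision.

## References

1. P. W. Anderson, Random-phase approximation in the theory of superconductivity, *Phys. Rev.* 112 (1958), 1900.
2. S. Bachmann, A. Bols, W. De Roeck, M. Fraas, A many-body index for quantum charge transport, *Commun. Math. Phys.* 375 (2020), 1249.
3. J. Bardeen, L. N. Cooper, J. R. Schrieffer, Theory of superconductivity, *Phys. Rev.* 108 (1957), 1175.
4. N. N. Bogoliubov Jr., *A Method for Studying Model Hamiltonians*, Pergamon, 1972.
5. J.-B. Bru, W. de Siqueira Pedra, K. Rodrigues Alves, From short-range to mean-field models in quantum lattices, *Adv. Theor. Math. Phys.* 28 (2024).
6. J. Dereziński, K. A. Meissner, M. Napiórkowski, On the energy-momentum spectrum of a homogeneous Fermi gas, *Ann. Henri Poincaré* 14 (2013), 1.
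7. J. Dereziński, M. Napiórkowski, Excitation spectrum of interacting bosons in the mean-field infinite-volume limit, *Ann. Henri Poincaré* 15 (2014), 2409.
8. J. Feldman, J. Magnen, V. Rivasseau, E. Trubowitz, Ward identities and a perturbative analysis of a U(1) Goldstone boson in a many fermion system, *Helv. Phys. Acta* 66 (1993), 498.
9. R. Haag, The mathematical structure of the Bardeen–Cooper–Schrieffer model, *Nuovo Cimento* 25 (1962), 287.
10. C. Hainzl, E. Hamza, R. Seiringer, J. P. Solovej, The BCS functional for general pair interactions, *Commun. Math. Phys.* 281 (2008), 349.
11. C. Hainzl, R. Panza, A simple derivation of the zero-temperature BCS functional from the reduced BCS Hamiltonian, arXiv:2609.04060.
12. M. B. Hastings, Lieb–Schultz–Mattis in higher dimensions, *Phys. Rev. B* 69 (2004), 104431.
13. M. B. Hastings, T. Koma, Spectral gap and exponential decay of correlations, *Commun. Math. Phys.* 265 (2006), 781.
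14. J. Henheik, A. B. Lauritsen, The BCS energy gap at high density, *J. Stat. Phys.* 189 (2022), 5.
15. S. Knabe, Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets, *J. Stat. Phys.* 52 (1988), 627.
16. J. L. Lebowitz, O. Penrose, Rigorous treatment of the van der Waals–Maxwell theory of the liquid-vapor transition, *J. Math. Phys.* 7 (1966), 98.
17. E. H. Lieb, Two theorems on the Hubbard model, *Phys. Rev. Lett.* 62 (1989), 1201.
18. E. H. Lieb, D. W. Robinson, The finite group velocity of quantum spin systems, *Commun. Math. Phys.* 28 (1972), 251.
19. V. Mastropietro, Gap generation in the BCS model with finite range temporal interaction, arXiv:cond-mat/0507717.
20. B. Nachtergaele, R. Sims, A. Young, Lieb–Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems, *Contemp. Math.* 717 (2018), 93.
21. M. Napiórkowski, *Excitation spectrum and quasiparticles in quantum gases. A rigorous approach*, Ph.D. thesis, University of Warsaw, arXiv:1409.0635.
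22. R. Seiringer, The excitation spectrum for weakly interacting bosons, *Commun. Math. Phys.* 306 (2011), 565.
23. W. Thirring, A. Wehrl, On the mathematical structure of the B.C.S.-model, *Commun. Math. Phys.* 4 (1967), 303.
24. H. Wagner, Long-wavelength excitations and the Goldstone theorem in many-particle systems with "broken symmetries", *Z. Phys.* 195 (1966), 273.
25. K.-O. Widman, Hölder continuity of solutions of elliptic systems, *Manuscripta Math.* 5 (1971), 299.
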